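\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pd}{\partial}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\title[Ancient $H^\alpha$-flows]{Ancient asymptotically cylindrical flows by powers of the mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study mean convex ancient weak solutions of the flow by $H^\alpha$, $\alpha>1$, whose blow-down is a shrinking cylinder. For non-integer $\alpha$ we classify those asymptotic to $S^{n-1}\times\R$, without assuming convexity, symmetry or noncollapsing. They are rotationally symmetric, and they are parametrized by the polynomials of degree less than $1+\alpha$. In particular, the compact solution is unique up to symmetries exactly when $\alpha<3$. Among convex solutions we prove uniqueness for every $\alpha>1$. We also obtain asymptotics and, for generic polynomials, existence and uniqueness near all cylinders $S^m\times\R^k$.
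\end{abstract}

\maketitle

\section{Introduction}

\subsection{Ancient solutions}
An evolving hypersurface is called \emph{ancient} if its past is infinite. Such solutions model a flow near its singularities, and one hopes that they are rare enough to be listed.

For Mean Curvature Flow, the ancient solutions that resemble a round cylinder as $t\to-\infty$ are now known. The compact ones, the ancient ovals, were constructed by White \cite{Wh} and by Haslhofer and Hershkovits \cite{HH}. Angenent, Daskalopoulos and Sesum found their asymptotics \cite{ADS1} and proved their uniqueness in the two-convex class \cite{ADS2}. Brendle and Choi \cite{BC} treated noncompact surfaces. Choi, Haslhofer, Hershkovits and White \cite{CHHW} showed, with no convexity assumption, that an ancient flow asymptotic to $S^{n-1}\times\R$ is the cylinder, the bowl or the oval. Bamler and Lai \cite{BL} obtained the classification for all cylinders; see also \cite{CDZ}. Every flow on their list is convex.

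We are concerned with the flow of hypersurfaces in $\R^{n+1}$ whose speed is a power $H^\alpha$, $\alpha>1$, of the mean curvature. Schulze \cite{Sch} continued this flow through singularities and used it to prove isoperimetric inequalities. Much less is known about its ancient solutions. Chen \cite{Ch} extended results of X.-J.~Wang \cite{XJW} on convex curves and translating surfaces, and raised the problem of classifying convex ancient solutions. Risa and Sinestrari \cite{RS} constructed rotationally symmetric ovals that have the cylinder as a blow-down. For nonlinear speeds of degree one, rotational symmetry results were proved in \cite{CLV}. For $H^\alpha$ with $\alpha>1$ and $n\ge2$ we know of no earlier uniqueness theorem for ovals. No substitute for Huisken's monotonicity formula is known either.

\begin{problem}\label{problem}
Classify the mean convex ancient $H^\alpha$-flows that are asymptotic to a shrinking cylinder. Are they rotationally symmetric? Are they convex? Is the compact flow asymptotic to $S^{n-1}\times\R$ unique?
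\end{problem}

We solve this problem for the cylinder $S^{n-1}\times\R$, in all dimensions and for all non-integer $\alpha>1$. The flows are always rotationally symmetric, they need not be convex, and the answer to the last question changes at $\alpha=3$.

\subsection{Weak solutions}
Fix $\alpha>1$ and integers $m,k\ge1$, and put
\[
n=m+k,\qquad \gamma=1+\alpha,\qquad \beta=1-\frac1\alpha .
\]
We write points of $\R^{n+1}$ as $X=(x,y)\in\R^{m+1}\times\R^k$, and set $r=|x|$. We rescale time so that the speed is $(H/m)^\alpha$. A mean convex flow that sweeps out $\R^{n+1}$ consists of the boundaries of the sets $K_t=\{v\le -t\}$, where $v$ solves
\begin{equation}\label{eq-main}
\cF[v]:=\Delta v-\frac{D^2v(Dv,Dv)}{|Dv|^2}-m|Dv|^\beta=0 .
\end{equation}
The first two terms are the trace of $D^2v$ on the hyperplane $(Dv)^\perp$.

\begin{definition}
An upper semicontinuous function $u$ is a \emph{subsolution} if
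\begin{enumerate}
\item[(S1)] $\cF[\phi](Z)\ge0$ whenever $\phi\in C^2$, $D\phi(Z)\neq0$ and $u-\phi$ has a local maximum at $Z$;
\item[(S2)] no function $u-C|\cdot-Z|^{\gamma+1}$ has a local maximum at $Z$.
\end{enumerate}
A lower semicontinuous function $v$ is a \emph{supersolution} if $\cF[\phi](Z)\le0$ whenever $\phi\in C^2$, $D\phi(Z)\ne0$ and $v-\phi$ has a local minimum at $Z$. A \emph{solution} is a function that is both.
\end{definition}

Condition (S2) is the condition of Ishii and Souganidis \cite{IS} at points of vanishing gradient, applied to $v(X)+t$. It excludes constants. The \emph{symmetries} of \eqref{eq-main} are the rigid motions, the addition of constants, and the rescalings
\[
v_\lambda(X)=\lambda^{-\gamma}v(\lambda X).
\]

\subsection{Asymptotically cylindrical solutions}
The shrinking cylinder $S^m\times\R^k$ corresponds to $v_0=r^\gamma/\gamma$. We call $\{r=0\}$ its axis.

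\begin{definition}
A solution $v$ on $\R^{n+1}$ is \emph{asymptotically cylindrical} if every sequence $\lambda\to\infty$ has a subsequence along which $v_\lambda$ converges to a rotated copy of $v_0$, locally uniformly on $\R^{n+1}$ and locally smoothly away from the axis of the limit.
\end{definition}

The rotation may depend on the subsequence. We assume nothing about the regularity of $v$ near the axis, which is where the tips and singularities of the flow are found.

To each polynomial $P$ on $\R^k$ of degree less than $\gamma$ we attach in \S\ref{sec-formal} an approximate solution. It is a finite sum that begins with
\begin{equation}\label{eq-VP}
V_P=\frac{r^\gamma}{\gamma}+P(y)-\frac{\alpha}{2m}r^2\Delta P+\Bigl(\frac{\alpha^2}{m(\alpha-1)}-\frac12\Bigr)r^{1-\alpha}|DP|^2+\cdots .
\end{equation}
By a \emph{cone} we always mean a set $\{|y|\le Lr\}$. We say that $v$ has \emph{profile} $P$ if
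\begin{equation}\label{eq-rate}
|v-v_0|\le C(1+|X|)^\mu\quad\text{for some }\mu<\gamma,
\end{equation}
and $v-V_P\to0$ as $|X|\to\infty$ in every cone.

\begin{theorem}\label{thm-asymptotics}
Let $v$ be asymptotically cylindrical. Assume that
\begin{enumerate}
\item[(a)] $\alpha$ is not an integer, or
\item[(b)] all the sets $K_t$ are convex, or
\item[(c)] \eqref{eq-rate} holds after a rotation.
\end{enumerate}
Then, after a rigid motion, $v$ has a unique profile $P$ of degree less than $\gamma$.
\end{theorem}

We call $P$ \emph{nondegenerate} if it is constant, or if its homogeneous part of top degree has no critical point in $\R^k\setminus\{0\}$. This holds for generic $P$, and for every $P$ if $k=1$.

\begin{theorem}\label{thm-unique}
Let $\alpha>1$. For every nondegenerate polynomial $P$ of degree less than $\gamma$ there is exactly one solution $v_P$ with profile $P$. It is a function of $(r,y)$ and is nondecreasing in $r$.
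\end{theorem}

For $k=1$ these two results lead to the classification.

\begin{theorem}\label{thm-necks}
Let $k=1$, and let $\alpha>1$ not be an integer. Up to rigid motions, the asymptotically cylindrical solutions are exactly the functions $v_P$, where $P$ ranges over all real polynomials in one variable of degree less than $1+\alpha$. For integer $\alpha>1$ the same is true within the class of solutions satisfying \textup{(c)}.
\end{theorem}

\begin{corollary}\label{cor-necks}
Let $k=1$, and consider asymptotically cylindrical solutions up to symmetries.
\begin{enumerate}
\item[(i)] For every $\alpha>1$, a solution with convex $K_t$ is the cylinder $v_0$, the translator with profile $y$, or the compact solution with profile $y^2$.
\item[(ii)] For every $\alpha>1$, the solution with profile $-y^2$ is not convex.
\item[(iii)] If $1<\alpha<3$ and $\alpha\ne2$, exactly one solution has compact $K_t$. If $\alpha>3$, there are also solutions with compact, nonconvex $K_t$, for example the one with profile $y^4$.
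\end{enumerate}
\end{corollary}

Three questions are left open. For integer $\alpha$ the linearized equation has additional neutral modes, and we do not treat nonconvex solutions that violate \eqref{eq-rate}. For $k\ge2$ we do not prove existence or uniqueness for degenerate $P$. Finally, we do not study the smoothness of $v_P$ near the axis.

\subsection{Outline of the paper}
Section \ref{sec-properties} contains the comparison principle, the linear theory and the approximate solutions. In section \ref{sec-apriori} we construct barriers, and in section \ref{sec-parabolic} we prove Theorem \ref{thm-asymptotics}. In section \ref{sec-intermediate} we extend the asymptotics to the complement of a thin neighborhood of the axis. In section \ref{sec-tip} we prove a maximum principle in that neighborhood. It requires no description of the tips, and this is what allows us to dispense with convexity. In section \ref{sec-construct} we construct the solutions and finish the proofs.

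Several of the tools have precedents. Expansion in Hermite functions, together with a bound for the outer region in terms of the inner one, is used in \cite{ADS1}. The use of barriers to prevent concentration along the axis in a blow-up argument follows Sz\'ekelyhidi \cite{Sz} and Edelen and Sz\'ekelyhidi \cite{ES}. Deducing that two flows coincide from their agreement to high order is part of the strategy of \cite{BL}. The computation in section \ref{sec-tip} is a version, for level sets, of Caffarelli's sup-convolution over balls of variable radius \cite{Caf}. Global solutions of the thin obstacle problem with compact contact set were parametrized by polynomials in \cite{ERW}.

\section{Basic properties of solutions}\label{sec-properties}

\subsection{The comparison principle}
We use the theorem on sums \cite[Theorem 3.2]{CIL} in the following form. Let $u$ be upper and $v$ lower semicontinuous, let $\phi\in C^2$, and suppose that $u(X)-v(Y)-\phi(X,Y)$ has a local maximum at $(X,Y)$. Then for each $\kappa>0$ there are symmetric matrices $A,B$ such that $(D_X\phi,A)$ lies in the closed superjet of $u$ at $X$, $(-D_Y\phi,B)$ lies in the closed subjet of $v$ at $Y$, and
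\begin{equation}\label{eq-sums}
A(a,a)-B(b,b)\le D^2\phi\bigl((a,b),(a,b)\bigr)+\kappa(|a|^2+|b|^2)\quad\text{for all }a,b.
\end{equation}
By continuity, the viscosity inequalities hold for such jets if their gradients are nonzero.

\begin{lemma}\label{lem-comparison}
{\upshape(a)} There is $c_0>0$ such that every subsolution near $\bar B_s(Z)$ satisfies
\begin{equation}\label{eq-growth}
\max_{\bar B_s(Z)}u\ge u(Z)+c_0s^\gamma .
\end{equation}
{\upshape(b)} Let $u$ be a subsolution and $v$ a supersolution in a bounded open set, both semicontinuous up to the boundary. If $u\le v$ on the boundary, then $u\le v$ everywhere.
\end{lemma}

\begin{proof}
(a) Let $\psi=c_0|X-Z|^{\gamma+1}/s$ with $c_0(\gamma+1)<(m/n)^\alpha$. Then $\cF[\psi]<0$ for $0<|X-Z|<s$. By (S1) and (S2), the maximum of $u-\psi$ over the ball is attained on its boundary.

(b) Otherwise, for some $\lambda>1$, the function $\lambda u-v$ attains its maximum only in the interior. For large $\Lambda$ the function $\lambda u(X)-v(Y)-\Lambda|X-Y|^{\gamma+1}$ then has an interior maximum. There $X\ne Y$, by (S2). We obtain jets $(p,A)$ of $\lambda u$ and $(p,B)$ of $v$ with $p\neq0$. Taking the trace of \eqref{eq-sums} over $a=b\in p^\perp$ gives $m(\lambda^{1/\alpha}-1)|p|^\beta\le2n\kappa$. This is false for small $\kappa$.
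\end{proof}

Conversely, \eqref{eq-growth} for all small balls implies (S2).

\subsection{Linearization at the cylinder}
Write $x=r\omega$ with $\omega\in S^m$. The linearization of $\cF$ at $v_0$ is
\[
\cL w=\Delta_yw+\frac1{r^2}\Delta_{S^m}w+\frac m{\alpha}\,\frac{w_r}r .
\]
For $r>0$ we use the pointwise quantity $[w]=r^{1-\gamma}|Dw|+r^{2-\gamma}|D^2w|$. If $[U-v_0]+[w]\le\frac12$, then $D(U+w)\neq0$. Moreover, by scaling and Taylor's theorem,
\begin{equation}\label{eq-taylor}
r^2\bigl|\cF[U+w]-\cF[U]-\cL w\bigr|\le C\bigl([U-v_0]+[w]\bigr)\,r^\gamma[w].
\end{equation}

In the variables $\tau=\log r$ and $z=y/r$, the equation $\cL w=0$ becomes
\begin{equation}\label{eq-hermite}
w_\tau=z\cdot D_zw-\frac\alpha m(\Delta_z+\Delta_{S^m})w .
\end{equation}
The operator on the right is self-adjoint in $L^2(S^m\times\R^k,e^{-m|z|^2/2\alpha})$. Products of Hermite polynomials and spherical harmonics form an eigenbasis, and the spectrum is
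\[
\Sigma=\bigl\{j+\alpha\,\ell(\ell+m-1)/m:\ j,\ell=0,1,2,\dots\bigr\}.
\]
An eigenfunction $\psi$ with eigenvalue $\lambda$ gives a solution $r^\lambda\psi(\omega,y/r)$, which we call a \emph{Jacobi field of degree} $\lambda$. For $\ell\ge2$ the degree exceeds $2\alpha>\gamma$. Hence the Jacobi fields of degree at most $\gamma$ are spanned by
\begin{equation}\label{eq-fields}
h_Q=\sum_{i\ge0}\frac1{i!}\Bigl(-\frac{\alpha r^2}{2m}\Bigr)^i\Delta^iQ(y),\qquad r^{\alpha-1}x\cdot b,\qquad r^{\alpha-1}x\cdot By .
\end{equation}
Here $Q$ is a polynomial of degree at most $\gamma$, $b$ is a vector and $B$ is a matrix. The last two fields have degrees $\alpha$ and $\gamma$. They come from translating and rotating $v_0$.

\begin{lemma}\label{lem-liouville}
Let $\cL w=0$ in $\{r>0\}$, and let $w$ grow polynomially in $y$, locally uniformly in $r$. If $|w|\le Cr^\sigma(|X|/r)^C$ for $r\ge1$, then $w$ is a finite sum of Jacobi fields of degree at most $\sigma$.
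\end{lemma}

\begin{proof}
By \eqref{eq-hermite}, the coefficient of $w$ along an eigenfunction with eigenvalue $\lambda$ is a multiple of $e^{\lambda\tau}$. It is also $O(e^{\sigma\tau})$ as $\tau\to\infty$, so it vanishes if $\lambda>\sigma$.
\end{proof}

\begin{lemma}\label{lem-compact}
Let $v_j$ be solutions and $U_j$ smooth functions, both converging to $v_0$ locally smoothly in $\{r>0\}$. Suppose that $e_j>0$, that $w_j=(v_j-U_j)/e_j$ is locally bounded in $\{r>0\}$ uniformly in $j$, and that $\cF[U_j]/e_j\to0$ locally uniformly. Then a subsequence of $w_j$ converges locally uniformly to a smooth solution of $\cL w=0$.
\end{lemma}

\begin{proof}
Subtracting $\cF[U_j]$ from $\cF[v_j]=0$ gives a linear equation for $w_j$ with right hand side $-\cF[U_j]/e_j$. Its second order part is the trace of $D^2w_j$ on $(Dv_j)^\perp$, and its coefficients converge smoothly to those of $\cL$. In the coordinates $(t,\omega,y)$ with $t=-v_j$, it is therefore uniformly parabolic on compact sets. The interior estimates for linear parabolic equations give the result.
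\end{proof}

\subsection{The approximate solutions}\label{sec-formal}
For a function $v(r,y)$, let $\cF_\eps[v]$ be the result of replacing $\pd_y$ by $\eps\pd_y$ in $\cF[v]$:
\begin{multline*}
\cF_\eps[v]=\frac{mv_r}r-m\bigl(v_r^2+\eps^2|v_y|^2\bigr)^{\beta/2}+\eps^2\Delta_yv\\
+\frac{\eps^2|v_y|^2v_{rr}-2\eps^2v_r\,v_y\cdot v_{ry}-\eps^4v_{yy}(v_y,v_y)}{v_r^2+\eps^2|v_y|^2}.
\end{multline*}
We solve $\cF_\eps[\sum_i\eps^{2i}V^{(i)}]=0$ formally, starting from $V^{(0)}=v_0+P$. Call
\begin{equation}\label{eq-term}
T=r^\gamma(\log r)^l\prod_{\nu=1}^jr^{|a_\nu|-\gamma}\,\pd^{a_\nu}P(y),\qquad j\ge1,\quad|a_\nu|\ge1,
\end{equation}
a \emph{term of order} $\sum|a_\nu|$. The operator $r\pd_r$ preserves the order, and $r\pd_y$ raises it by one. By induction, the equation at order $\eps^{2i}$ says that $r\pd_rV^{(i)}$ is a known linear combination of terms of order $2i$. We integrate in $r$ without adding any term independent of $r$. Thus $V^{(i)}$ is a linear combination of terms of order $2i$, with coefficients that do not depend on $P$. We set
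\[
V_P=V^{(0)}+\dots+V^{(I)},
\]
where $I$ is fixed by the next lemma. Formula \eqref{eq-VP} displays $V^{(0)}+V^{(1)}$. If $P$ is constant, then $V_P=v_0+P$ is an exact solution.

Put $\Omega_\theta=\{r\ge|X|^\theta\}$. For an integer $1\le d<\gamma$ we have $(d-1)/\alpha<d/\gamma$, and we let $\vartheta(d)$ be the average of these two numbers.

\begin{lemma}\label{lem-V}
There are $I$ and $\delta\in(0,1)$, depending only on $\alpha$, such that the following holds for large $|X|$ whenever $1\le d=\deg P<\gamma$.
\begin{enumerate}
\item[(i)] In $\Omega_{\vartheta(d)}$ we have $[V_P-v_0]\le C|X|^{-\delta}$, $|\cF[V_P]|\le C|X|^{-4}$, and
\[
|V_P-v_0-P|+|X|\,|D_y(V_P-P)|\le Cr^\gamma|X|^{-\delta}.
\]
\item[(ii)] If $r^\gamma\ge|X|^d$, then $|V_P-v_0-P|\le Cr^2|X|^{d-2}(\log|X|)^C$.
\end{enumerate}
In addition, for all polynomials $P,Q$ of degree less than $\gamma$,
\begin{equation}\label{eq-PQ}
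V_{P+Q}=V_P+h_Q+O(|X|^{\deg Q-\delta})\quad\text{in every cone.}
\end{equation}
\end{lemma}

\begin{proof}
A term \eqref{eq-term} satisfies
\begin{equation}\label{eq-term-bound}
|\pd_r^b\pd_y^aT|\le Cr^{\gamma-b}|X|^{-|a|}(\log|X|)^l\prod_\nu r^{|a_\nu|-\gamma}|X|^{d-|a_\nu|}.
\end{equation}
For $1\le i\le d$ we have $\vartheta(d)>(d-1)/(\gamma-1)\ge(d-i)/(\gamma-i)$. Hence, if $\delta$ is small, the $\nu$-th factor in \eqref{eq-term-bound} is at most $|X|^{-2\delta|a_\nu|}$ in $\Omega_{\vartheta(d)}$. This gives the first and last bounds in (i).

Next, $r^{2-\gamma}\cF_\eps[\sum_{i\le I}\eps^{2i}V^{(i)}]$ is a fixed function, smooth near the origin, of the quantities
\[
r^{b+|a|-\gamma}\eps^{|a|}\pd_r^b\pd_y^a\Bigl(\sum_{i\le I}\eps^{2i}V^{(i)}-v_0\Bigr),\qquad 1\le b+|a|\le2 .
\]
By \eqref{eq-term-bound} these are polynomials in $\eps|X|^{-\delta}$ with bounded coefficients and no constant term. By construction the composite function vanishes to order $2I+2$ in $\eps$. Its value at $\eps=1$ is therefore $O(|X|^{-\delta(2I+2)})$, and (i) follows for large $I$.

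For a term of order $2i\ge2$, the product in \eqref{eq-term-bound} equals $(|X|^d/r^\gamma)^j(r/|X|)^{2i}$. This gives (ii).

If $2I\ge\gamma$, the part of $V_P$ that is linear in $P$ is $h_P$. Every other term of $V_{P+Q}-V_P$ contains a derivative of $Q$ and at least one more factor. In a cone each such additional factor is $O(|X|^{-2\delta})$, which proves \eqref{eq-PQ}.
\end{proof}

\section{A priori estimates}\label{sec-apriori}

In this section and in section \ref{sec-intermediate} we state upper bounds for subsolutions. Each has a mirror image, a lower bound for supersolutions, which is proved in the same way.

\subsection{Barriers near the axis}

\begin{lemma}\label{lem-barriers}
There are $e_0,N>0$ such that for $0<e\le e_0$ there exist a supersolution $W^+_e$ and a subsolution $W^-_e$ in $\{r<1,\ |y|<1\}$, continuous up to the boundary, with
\[
e|y|^\gamma-Ner\le\pm(W_e^\pm-v_0)\le e|y|^\gamma .
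\]
\end{lemma}

\begin{proof}
Let $\psi=e|y|^\gamma$ and $b=|D\psi|\le\gamma e$. The function $\psi$ is convex, and
\[
\Delta\psi\le C\min\{e,\ e^{1/\alpha}b^\beta\}.
\]
Let $N_0$ be a large constant. The constants $C$ in this proof do not depend on it.

Put $W^-_e=v_0+N_0er-\psi$. By concavity of $s\mapsto s^\beta$, for $r>0$ we have
\[
|DW_e^-|^\beta\le(r^\alpha+N_0e+b)^\beta\le r^{\alpha-1}+\beta(N_0e+b)/r .
\]
Therefore, for large $N_0$,
\[
\cF[W_e^-]\ge\frac{m(r^\alpha+N_0e)}r-\Delta\psi-m|DW_e^-|^\beta\ge\frac{me}r\Bigl(\frac{N_0}\alpha-\gamma\Bigr)-Ce>0 .
\]
Because of the term $N_0er$, no $C^2$ function touches $W^-_e$ from above on the axis. So $W^-_e$ is a subsolution.

Put $W^+_e=f(r)+\psi$, where
\[
f(0)=0,\qquad f'=g=(r\zeta)^\alpha,\qquad \zeta=\frac{r^\alpha}{r^\alpha+N_0e}.
\]
This is a $C^2$ function, and $0\le r^\alpha-g\le\alpha r^\alpha(1-\zeta)\le\alpha N_0e$. We have $g/r=\zeta g^\beta$ and $0\le g'\le\alpha\gamma g/r$. With $p=(g^2+b^2)^{1/2}$ we find, for $r>0$,
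\[
p^{-\beta}\cF[W^+_e]\le p^{-\beta}\Bigl(\frac{mg}r+\frac{g'b^2}{p^2}+\Delta\psi\Bigr)-m\le-m(1-\zeta)+\alpha\gamma\zeta\frac{b^2}{p^2}+\frac{\Delta\psi}{p^\beta}.
\]
If $\zeta\le\zeta_0:=1/(4\alpha\gamma)$, the right side is at most $-\frac12+\frac14+Ce^{1/\alpha}$, which is negative for small $e$. If $\zeta\ge\zeta_0$, then $p\ge(\zeta_0r)^\alpha$, so the last two terms are at most $Cer^{-\alpha}$. Since $1-\zeta\ge N_0\zeta_0er^{-\alpha}$, the right side is negative for large $N_0$. On the axis, $\cF[W_e^+]\le0$ holds by continuity wherever $DW^+_e\neq0$. We may take $N=\alpha N_0$.
\end{proof}

\begin{corollary}\label{cor-axis}
Let $u$ be a subsolution near $Z=\{r\le\rho s,\ |y-y_0|\le s\}$, where $0<\rho\le1$. Let $c\in\R$, $0<A\le e_0s^\gamma$ and $A'\ge0$. If $u-v_0-c\le A$ on $Z$ and $u-v_0-c\le A'$ on $Z\cap\{r=\rho s\}$, then
\[
u-v_0-c\le A'+N\rho A\quad\text{on }Z\cap\{y=y_0\}.
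\]
\end{corollary}

\begin{proof}
We may assume $s=1$, $y_0=0$ and $c=0$. Now compare $u$ with $W^+_A+A'+N\rho A$.
\end{proof}

\subsection{Barriers outside a cone}

\begin{lemma}\label{lem-outer}
For every $M\ge\gamma+2$ there are $L\ge1$ and $\eps_0>0$ with the following property. Let $\mathcal D\subset\{|y|\ge Lr,\ r\ge1\}$ be closed. Let $\Gamma$ be a finite sum of positive multiples of functions $r^{-a}|y|^b$ with $1\le a\le M$ and $0\le b\le M$. Suppose that $U$ is smooth, that $u$ is a subsolution, and that
\[
[U-v_0]\le\eps_0,\qquad r^2|\cF[U]|\le\eps_0\Gamma,\qquad u-U\le\eps_0r^\gamma\quad\text{in }\mathcal D .
\]
If $u-U\le\Gamma$ on $\pd\mathcal D$, then $u-U\le\Gamma$ in $\mathcal D$.
\end{lemma}

\begin{proof}
We may add $\eps|y|^{\gamma+2}/r$ to $\Gamma$ and let $\eps\to0$ at the end. Then $u-U-\Gamma\to-\infty$ at infinity in $\mathcal D$. We have $r^\gamma[\Gamma]\le C_M\Gamma$ and
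\[
r^2\cL\bigl(r^{-a}|y|^b\bigr)=\Bigl(b(b+k-2)\frac{r^2}{|y|^2}-\frac{ma}\alpha\Bigr)r^{-a}|y|^b .
\]
Thus $r^2\cL\Gamma\le-\frac m{2\alpha}\Gamma$ if $L$ is large. Suppose that $u-U-\Gamma$ has a positive maximum. It is attained at an interior point, where $\Gamma<u-U\le\eps_0r^\gamma$. At that point \eqref{eq-taylor} gives
\[
r^2\cF[U+\Gamma]\le\Bigl(C_M'\eps_0-\frac m{2\alpha}\Bigr)\Gamma .
\]
For small $\eps_0$ this contradicts (S1).
\end{proof}

\section{Asymptotics of the parabolic region}\label{sec-parabolic}

In this section we prove Theorem \ref{thm-asymptotics}. We first show that the blow-down is unique and is approached at a polynomial rate. We then read off the profile, one degree at a time.

Both steps use the following remark. Let $\sigma'<\sigma''$, and let $E\ge0$ be locally bounded on $[R_0,\infty)$. Suppose that $E$ is $O(R^{\sigma''})$ but not $O(R^{\sigma'})$. Then there are $R_j\to\infty$ with $E(R_j)\ge R_j^{\sigma'}$ and
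\begin{equation}\label{eq-select}
E(R)\le2E(R_j)\max\bigl\{(R/R_j)^{\sigma'},(R/R_j)^{\sigma''}\bigr\}\quad\text{for all }R\ge R_0 .
\end{equation}
Indeed, for large $j$, take a point $R_j$ at which $E(R)/(R^{\sigma'}+j^{-1}R^{\sigma''})$ is at least half its supremum.

\subsection{The rate of convergence}

\begin{lemma}\label{lem-convex}
Suppose that the functions $v_j$ have convex sublevel sets, that $e_j\searrow0$, and that $(v_j-v_0)/e_j\to h_Q+r^{\alpha-1}x\cdot By$ locally uniformly in $\{r>0\}$, where $Q\ne0$ is homogeneous. Then $\deg Q\le2$ and $Q$ is convex.
\end{lemma}

\begin{proof}
Call the limit $w$, and fix $a\in\R$. The value of $v_j$ at the midpoint of the two points $((r\pm e_ja)\omega,y_\pm)$ is at most the larger of its values at these points. In the limit,
\[
w\bigl(x,\tfrac12(y_++y_-)\bigr)\le\max\bigl\{w(x,y_+)+ar^\alpha,\ w(x,y_-)-ar^\alpha\bigr\}.
\]
Optimizing in $a$ shows that $w$ is convex in $y$. So $h_{\pd_e^2Q}\ge0$ for all $e\in\R^k$. If $\deg Q\ge3$, this is a Jacobi field of positive degree. It is then orthogonal to the constants, so it vanishes. This forces $Q=0$, a contradiction. If $\deg Q\le2$, then $h_{\pd_e^2Q}=\pd_e^2Q$.
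\end{proof}

\begin{prop}\label{prop-rate}
In cases \textup{(a)} and \textup{(b)} of Theorem \ref{thm-asymptotics}, the bound \eqref{eq-rate} holds after a rotation.
\end{prop}

\begin{proof}
Choose $\mu\in(\alpha,\gamma)$ larger than every integer less than $\gamma$. For $R\ge1$ let
\[
E(R)=\min_{g\in O(n+1)}\ \sup_{B_R}|v-v_0\circ g|,
\]
and let $g_R$ be a minimizer. By assumption $E(R)=o(R^\gamma)$. By homogeneity,
\begin{equation}\label{eq-rotations}
\sup_{B_1}|v_0\circ g_R-v_0\circ g_{2R}|\le R^{-\gamma}\bigl(E(R)+E(2R)\bigr).
\end{equation}
If $E(R)=O(R^\mu)$, the proposition follows by summing \eqref{eq-rotations} over dyadic $R$.

Otherwise choose $R_j$ as in \eqref{eq-select}, with $\sigma'=\mu$ and $\sigma''=\gamma$. Put
\[
v_j=v_{R_j}\circ g_{R_j}^{-1},\qquad e_j=R_j^{-\gamma}E(R_j),\qquad w_j=(v_j-v_0)/e_j .
\]
Then $e_j\to0$, and $v_j\to v_0$ smoothly away from the axis. Summing \eqref{eq-rotations} and using \eqref{eq-select}, we get
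\[
\sup_{B_s}|w_j|\le Cs^\mu\quad(R_j^{-1}\le s\le1),\qquad \sup_{B_s}|w_j|\le Cs^\gamma(1+\log s)\quad(s\ge1).
\]
By Lemmas \ref{lem-compact} and \ref{lem-liouville}, a subsequence of $w_j$ converges in $\{r>0\}$ to a sum of Jacobi fields with degrees in $[\mu,\gamma]$. By \eqref{eq-fields} this sum is $h_Q+r^{\alpha-1}x\cdot By$, with $Q$ homogeneous of degree $\gamma>2$. In case (a) we must have $Q=0$. In case (b) the same follows from Lemma \ref{lem-convex}.

The limit is thus an infinitesimal rotation of $v_0\in C^2$. After rotating $v_j$ by a suitable angle of size $O(e_j)$, we have $v_j-v_0=O(e_j)$ on $B_3$, and $v_j-v_0=o(e_j)$ locally uniformly in $\{r>0\}$. Corollary \ref{cor-axis} and its mirror image, with $s=1$, now give
\[
\limsup_{j\to\infty}\,e_j^{-1}\sup_{B_1}|v_j-v_0|\le C\rho\quad\text{for every }\rho\in(0,1].
\]
But $\sup_{B_1}|v_j-v_0|\ge e_j$ by the definition of $E(R_j)$. This is a contradiction.
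\end{proof}

\subsection{Proof of Theorem \ref{thm-asymptotics}}
We may now assume \eqref{eq-rate}, with $\mu$ larger than $\alpha$ and larger than every integer less than $\gamma$. This bound is preserved by translations in $x$. Consider the statement
\begin{itemize}
\item[$(*_\sigma)$] After a translation in $x$, there is a polynomial $P$ of degree less than $\gamma$ such that $v-V_P=O(|X|^\sigma)$ in every cone.
\end{itemize}
It holds for $\sigma=\mu$, with $P=0$. Fix $\theta\in(\mu/\gamma,1)$ and put $\delta_1=\min\{\theta\delta,\gamma\theta-\mu\}\in(0,1)$.

\begin{lemma}
Let $0\le\sigma\le\mu$ and $\sigma'\in(\sigma-\delta_1,\sigma)\setminus\Sigma$. Then $(*_\sigma)$ implies $(*_{\sigma'})$.
\end{lemma}

\begin{proof}
Let $w=v-V_P$, and let $\cH$ be the span of the Jacobi fields of degree at most $\sigma$. Choose $\sigma''>\sigma$ such that $(\sigma,\sigma'']\cap\Sigma=\emptyset$, and choose $J$ with $J(1-\theta)\ge\mu+1$. Let $L$ be any number at least as large as the constant in Lemma \ref{lem-outer} for $M=J+\sigma''+\gamma+2$. For large $R$ put
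\[
A_R=\{R\le r\le4R,\ |y|\le Lr\},\qquad E(R)=\min_{h\in\cH}\ \sup_{A_R}|w-h|=O(R^\sigma),
\]
and let $h^R$ be a minimizer. We use a subscript $\lambda$ for the component of degree $\lambda$. All norms on $\cH$ are equivalent, so scaling gives
\begin{gather}
|h^R|+r^\gamma[h^R]\le C(R+|X|)^\sigma,\label{eq-h-size}\\
|(h^R-h^{2R})_\lambda|\le C\bigl(E(R)+E(2R)\bigr)(|X|/R)^\lambda .\label{eq-h-dyadic}
\end{gather}

We claim that $E(R)=O(R^{\sigma'})$. If not, let $R=R_j$ be as in \eqref{eq-select}, and put $U=V_P+h^R$. We work in the region $r\ge(R+|X|)^\theta$. There Lemma \ref{lem-V}, \eqref{eq-taylor} and \eqref{eq-h-size} give
\begin{equation}\label{eq-U}
\begin{gathered}
{}[U-v_0]\le C(R+|X|)^{-\delta_1},\qquad r^2|\cF[U]|\le C(R+|X|)^{\sigma-\delta_1},\\
|v-U|\le C(R+|X|)^\mu\le CR^{-\delta_1}r^\gamma .
\end{gathered}
\end{equation}
Sum \eqref{eq-h-dyadic} over dyadic scales, using \eqref{eq-select} and $\sigma'>-1$. This yields
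\begin{equation}\label{eq-inner}
|v-U|\le CE(R)\bigl(R/r+(r/R)^{\sigma''}\bigr)\quad\text{for }|y|\le Lr .
\end{equation}
On $\mathcal D=\{|y|\ge Lr,\ r\ge(R+|X|)^\theta\}$ we use the barrier
\[
\Gamma=C_1E(R)\,(R/r)^J\bigl(1+(|y|/R)^{J+\sigma''}\bigr).
\]
Since $E(R)\ge R^{\sigma'}$, we have
\[
\Gamma\ge cC_1\Bigl(\frac{R+|X|}r\Bigr)^J(R+|X|)^{\sigma'}.
\]
Choose $C_1$ large, independently of $j$. Then $|v-U|\le\Gamma$ on $\pd\mathcal D$. This follows from \eqref{eq-inner} where $|y|=Lr$, and from \eqref{eq-U} and the choice of $J$ where $r=(R+|X|)^\theta$. For large $j$ the other hypotheses of Lemma \ref{lem-outer} follow from \eqref{eq-U}. Hence $|v-U|\le\Gamma$ in $\mathcal D$.

The functions $(v-U)(R_jX)/E(R_j)$ are therefore locally bounded in $\{r>0\}$. Since $R_j^{\sigma-\delta_1}=o(E(R_j))$, Lemma \ref{lem-compact} applies to them. The limit grows polynomially in $y$, and for $r\ge1$ it is bounded by $Cr^{\sigma''}(|X|/r)^{J+\sigma''}$. By Lemma \ref{lem-liouville} it belongs to $\cH$. The convergence is uniform on $A_1$, which contradicts the minimality of $h^{R_j}$. This proves the claim.

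Now let $R\to\infty$ through powers of $2$ in \eqref{eq-h-dyadic}. The components of $h^R$ of degree $\lambda>\sigma'$ converge, with error $O(R^{\sigma'-\lambda}|X|^\lambda)$. Those of degree $\lambda<\sigma'$ are themselves $O(R^{\sigma'-\lambda}|X|^\lambda)$. Thus
\[
w=h_Q+r^{\alpha-1}x\cdot b+O(|X|^{\sigma'})\quad\text{for }|y|\le Lr,
\]
where only degrees in $(\sigma',\sigma]$ occur. In particular $Q$ and $b$ do not depend on $L$, and $b=0$ unless $\alpha\le\sigma$. By \eqref{eq-PQ} and Lemma \ref{lem-V}(i),
\[
v(x,y)=V_{P+Q}(x+b,y)+O(|X|^{\sigma'})
\]
in every cone. This is $(*_{\sigma'})$.
\end{proof}

After finitely many steps we reach $(*_\sigma)$ with $\sigma<0$, so $v$ has a profile. If $P$ and $P+Q$ are both profiles, then \eqref{eq-PQ} shows that the part of $Q$ of top degree vanishes. Hence $Q=0$. \qed

\section{Intermediate region}\label{sec-intermediate}

Let $P$ have degree $d<\gamma$, and write $V=V_P$. We say that a subsolution $u$ on $\R^{n+1}$ has \emph{profile at most} $P$ if $u\le v_0+C(1+|X|)^\mu$ for some $\mu\in(d,\gamma)$, and $\limsup(u-V)\le0$ in every cone. Supersolutions with \emph{profile at least} $P$ are defined in the same way. All limits in this section are taken as $|X|\to\infty$.

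\begin{lemma}\label{lem-propagate}
Let $u$ have profile at most $P$, with $d\ge1$, and let $\vartheta(d)\le\theta'<\theta<1$. If $u-V\le o(r^\gamma)$ in $\Omega_{\theta'}$, then $\limsup(u-V)\le0$ in $\Omega_\theta$.
\end{lemma}

\begin{proof}
Choose $a\ge1$ so large that $b:=\theta'a+\gamma<\theta a$. Given $\eta>0$, we apply Lemma \ref{lem-outer} with
\[
U=V+\eta,\qquad\Gamma=C_1(r^{-1}+r^{-a}|y|^b),\qquad \mathcal D=\Omega_{\theta'}\cap\{|y|\ge Lr,\ |X|\ge R\}.
\]
For large $R$, and any $C_1\ge1$, the hypotheses in $\mathcal D$ follow from Lemma \ref{lem-V}(i), and $u\le U$ where $|y|=Lr$. Where $r=|X|^{\theta'}$ we have $r^{-a}|y|^b\ge c|X|^\gamma$. The rest of $\pd\mathcal D$ is bounded. So $u-U\le\Gamma$ on $\pd\mathcal D$ for large $C_1$, and hence in $\mathcal D$. Finally, $\Gamma\to0$ in $\Omega_\theta$, and in the cone $|y|\le Lr$ there is nothing to prove.
\end{proof}

\begin{prop}\label{prop-intermediate}
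Let $u$ be a subsolution with profile at most $P$. If $P$ is constant, then $u\le v_0+P$. If $d\ge1$, then $u\le v_0+C(1+|X|)^d$, and there are $\theta<d/\gamma<\bar\theta<1$, with $\theta>\vartheta(d)$, such that
\begin{gather}
\limsup\,(u-V)\le0\quad\text{in }\Omega_\theta,\label{eq-int-a}\\
u\le v_0+P+o(|y|^d)\quad\text{for }r\le|y|^{\bar\theta}.\label{eq-int-b}
\end{gather}
\end{prop}

\begin{proof}
Let $S(R)=\sup_{B_R}(u-v_0)_+$, and fix $\rho\le1$ with $N\rho\le3^{-\gamma}$. By \eqref{eq-PQ}, $V-v_0=O(|X|^d)$ in cones. Corollary \ref{cor-axis} with $s=R$ gives, for large $R$,
\[
S(R)\le CR^d+3^{-\gamma}S(3R).
\]
Since $S(R)=O(R^\mu)$, iteration yields $S(R)\le CR^d$. If $P$ is constant we may assume $P=0$. The term $CR^d$ can then be replaced by $o(1)$, and iteration yields $S(R)\to0$. As $S$ is nondecreasing, $S\equiv0$.

Now let $d\ge1$. If $\theta'>\mu/\gamma$, then $u-V\le C|X|^\mu=o(r^\gamma)$ in $\Omega_{\theta'}$. So Lemma \ref{lem-propagate} gives $\limsup(u-V)\le0$ in $\Omega_{\theta_1}$ for some $\theta_1\in(\mu/\gamma,1)$. Choose $\kappa>0$ with $\bar\theta:=1-2\kappa>\theta_1$. For $R=|y_0|$ large, we apply Corollary \ref{cor-axis} with
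\[
s=R^{1-\kappa},\qquad\rho=R^{-\kappa},\qquad c=P(y_0),\qquad A=CR^d\le e_0s^\gamma .
\]
The side $r=\rho s=R^{\bar\theta}$ lies in $\Omega_{\theta_1}$. There $u\le V+1$ and $|P(y)-P(y_0)|\le CR^{d-\kappa}$. By Lemma \ref{lem-V}(ii) we may take $A'=CR^{d-\kappa}$. We obtain
\[
u\le v_0+P+C|y|^{d-\kappa}\quad\text{for }r\le|y|^{\bar\theta}\text{ and }|y|\text{ large},
\]
which implies \eqref{eq-int-b}.

Finally, choose $\max\{\vartheta(d),(d-\kappa)/\gamma\}<\theta'<\theta<d/\gamma$. A distant point of $\Omega_{\theta'}$ either lies in $\Omega_{\theta_1}$ or satisfies $r\le|y|^{\bar\theta}$. In both cases $u-V\le o(r^\gamma)$; in the second we use the last estimate and Lemma \ref{lem-V}(i). Lemma \ref{lem-propagate} now gives \eqref{eq-int-a}.
\end{proof}

\section{Tip region}\label{sec-tip}

Outside $\Omega_\theta$ two solutions with the same profile are only known to differ by $o(|y|^d)$. To absorb this error we move one of them slightly in the direction of $DP$. The motion is not a symmetry of the equation. We compensate for that by also taking an infimum over balls whose radius is strictly convex in $x$. Since $\gamma\theta<d$, the cost of doing so is of lower order.

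\begin{prop}\label{prop-tip}
Let $P$ be nondegenerate. If $u$ is a subsolution with profile at most $P$, and $v$ is a supersolution with profile at least $P$, then $u\le v$.
\end{prop}

For constant $P$ this is part of Proposition \ref{prop-intermediate}. The rest of the section treats $d\ge1$.

\subsection{The auxiliary function}
Take $\theta$ such that Proposition \ref{prop-intermediate} holds for both $u$ and $v$, and fix $\sigma\in(\theta,d/\gamma)$. We choose parameters in the following order: $M\ge1$ large, depending only on $n$ and $P$; then $\eta>0$ arbitrary; then $R$ large; then $\eps$ small; and then $\Lambda$ large. Constants $C$ depend only on $n$ and $P$. Constants $C_R$ may depend on everything except $\eps$ and $\Lambda$.

Put
\[
\varrho(y)=(R^2+|y|^2)^{\sigma/2},\qquad c(X)=M\Bigl(\varrho+\frac{r^2}\varrho\Bigr),\qquad\cT=\Bigl\{r\le\frac\varrho{4M}\Bigr\}.
\]
On $\cT$ we have $|D_xc|\le\frac12$, $D_yc=o(1)$ and $D^2c=2M\varrho^{-1}(\Pi+o(1))$, uniformly as $R\to\infty$. Here $\Pi$ is the projection onto $\R^{m+1}$, whose trace on any hyperplane is at least $m$. So for large $R$ we have, on $\cT$,
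\begin{equation}\label{eq-c}
M\varrho\le c\le2M\varrho,\qquad|Dc|\le1,\qquad\operatorname{tr}_{p^\perp}D^2c\ge M/\varrho\quad\text{for all }p\ne0 .
\end{equation}

Let $P_d$ be the part of $P$ of degree $d$. Let $\chi$ be a smooth function with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Set
\[
s(y)=\chi(|y|/R)\,|y|^{2-d}DP_d(y),\qquad T(X)=(x,\,y+\eps s(y)).
\]
Then $|s|\le C|y|$, $|Ds|\le C$ and $|D^2s|\le C/\varrho$. On the closed set
\[
\cS=\{(X,Y):X\in\cT,\ |T(X)-Y|\le2\eps c(X)\}
\]
we consider
\[
\Phi(X,Y)=u(X)-v(Y)-\Lambda\,G_+^{\gamma+1},\qquad G=|T(X)-Y|-\eps c(X).
\]
We will show that
\begin{equation}\label{eq-Phi}
\Phi\le2\eta+C_R\,\eps\quad\text{on }\cS .
\end{equation}
This proves the proposition. Indeed, a given point $X$ satisfies $X\in\cT$ and $T(X)=X$ once $R$ is large. Then $u(X)-v(X)=\Phi(X,X)$, and we let $\eps\to0$ and $\eta\to0$.

\subsection{The boundary and infinity}
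Write $Y=(x',y')$. On $\cS$ both $|x'-x|$ and $|y'-y-\eps s(y)|$ are at most $4\eps M\varrho$. By nondegeneracy, $s\cdot DP\ge2c_1|y|^d$ for large $|y|$, with $c_1>0$. For small $\eps$, Taylor's theorem gives
\begin{equation}\label{eq-gain}
P(y')-P(y)\ge\eps\,(c_1|y|^d-C_R)\quad\text{on }\cS .
\end{equation}
We have $|x|,|x'|\le\varrho$ and $\varrho^\gamma=o(|y|^d)$. So \eqref{eq-int-b}, its mirror image and \eqref{eq-gain} show that $u(X)-v(Y)\to-\infty$ at infinity in $\cS$. Hence $u(X)-v(Y)$ is bounded above on $\cS$, and $\Phi$ attains its maximum.

Where $|T(X)-Y|=2\eps c(X)$ we have $G\ge\eps M$. There $\Phi\le0$ if $\Lambda$ is large.

Suppose that $X\in\pd\cT$. Then $r=\varrho/4M$, and $|x'-x|\le r/2$ for small $\eps$. For large $R$, the segment from $X$ to $Y$ lies in $\Omega_\theta$ and is far from the origin. By \eqref{eq-int-a} and its mirror image,
\[
u(X)-v(Y)\le V(X)-V(Y)+2\eta .
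\]
On the segment, Lemma \ref{lem-V}(i) gives $|D_xV|\le C_R\varrho^\alpha$ and $|D_y(V-P)|\le C_R\varrho^\gamma/|X|$. Also $|y'-y|\le C_R\eps|X|$. With \eqref{eq-gain} we get
\[
V(X)-V(Y)\le\eps\,(C_R\varrho^\gamma-c_1|y|^d+C_R)\le C_R\,\eps .
\]
Thus \eqref{eq-Phi} holds on $\pd\cS$. It remains to exclude an interior maximum.

\subsection{Interior points}
Suppose that $\Phi$ has a maximum at an interior point $(X,Y)$. If $G\le0$ there, then $u(X')\le u(X)+C\Lambda|X'-X|^{\gamma+1}$ for $X'$ near $X$, with $C$ now also depending on $\alpha$. This contradicts (S2).

So $G>0$. Let $\xi$ be the unit vector in the direction of $T(X)-Y$, and let $\lambda=(\gamma+1)\Lambda G^\gamma>0$. The theorem on sums provides jets $(p,A)$ of $u$ and $(\lambda\xi,B)$ of $v$, where
\[
p=\lambda D_XG=\lambda(\xi+\eps\zeta),\qquad|\zeta|\le C_0:=1+\sup|Ds| .
\]
Choose orthonormal bases $a_1,\dots,a_n$ of $p^\perp$ and $b_1,\dots,b_n$ of $\xi^\perp$ with $|a_i-b_i|\le C\eps$. Put $t=1-C_0\eps\in(0,1)$. Since $|p|\ge t\lambda$, the viscosity inequalities give
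\begin{equation}\label{eq-lower}
\sum_i\bigl(A(a_i,a_i)-B(tb_i,tb_i)\bigr)\ge m|p|^\beta-mt^2\lambda^\beta\ge0 .
\end{equation}
The differential of $G$ vanishes on each vector $(a_i,tb_i)$. On these vectors the Hessian of $\Lambda G^{\gamma+1}$ therefore equals $\lambda D^2G$, and
\[
D^2G\bigl((a_i,tb_i),(a_i,tb_i)\bigr)\le\frac{|DT\,a_i-tb_i|^2}{|T(X)-Y|}+\eps|D^2s|-\eps D^2c(a_i,a_i).
\]
Here $|DT\,a_i-tb_i|\le C\eps$ and $|T(X)-Y|>\eps c\ge\eps M\varrho$. We sum over $i$, use \eqref{eq-sums}, \eqref{eq-c} and \eqref{eq-lower}, and let $\kappa\to0$. The result is
\[
0\le\frac{\lambda\eps}\varrho\Bigl(\frac CM+C-M\Bigr).
\]
This is false for large $M$. Hence \eqref{eq-Phi} holds, and Proposition \ref{prop-tip} is proved. \qed

\section{Constructing the solutions}\label{sec-construct}

\subsection{Global barriers}

\begin{lemma}\label{lem-global}
Let $1\le d=\deg P<\gamma$. There are a continuous subsolution $v^-$ and a continuous supersolution $v^+$ on $\R^{n+1}$, both with profile $P$, such that $v^-\le v^+$.
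\end{lemma}

\begin{proof}
Fix $\mu\in(d,\gamma)$ and write $\langle y\rangle=\max\{1,|y|\}$. We build the barriers around $\hat V(X)=R^{-\gamma}V_P(RX)$, with $R$ large, and scale back at the end.

\emph{Barriers along the axis.} Choose $a\in(0,\frac12)$ with $2^{\mu-\gamma}+2^{\mu+1}a<1$, and $\rho\in(0,1]$ with $N\rho\le a/2$. For $0<e\le e_0$ and $s=1,2,4,\dots$ define
\[
U_s^\pm(X)=s^\gamma\,W^\pm_{es^{\mu-\gamma}}(X/s)\pm aes^\mu\quad\text{on }Z_s=\{r<\rho s,\ |y|<s\}.
\]
By Lemma \ref{lem-barriers}, $U^+_s$ is a supersolution, $U_s^-$ is a subsolution, and
\begin{equation}\label{eq-Us}
es^\mu\bigl(|y/s|^\gamma+a/2\bigr)\le\pm(U^\pm_s-v_0)\le es^\mu\bigl(|y/s|^\gamma+a\bigr).
\end{equation}

\emph{Barriers away from the axis.} Choose $J$ with $\theta:=(2J-\mu)/(2J+1)>\mu/\gamma$, and let
\[
\Gamma=c_2\,r^{-1}\bigl(L^2+|y|^2/r^2\bigr)^J .
\]
We have $r\Gamma_r\le-\Gamma$, $r^2\Delta_y\Gamma\le C_JL^{-2}\Gamma$ and $r^\gamma[\Gamma]\le C\Gamma$. Fix $L$ so large that $r^2\cL\Gamma\le-\frac m{2\alpha}\Gamma$. Then fix $c_2>0$ so small that $\Gamma\le a/4$ wherever $r\ge\rho\langle y\rangle$. Let
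\[
\cU=\{r>0,\ \Gamma<2^{\mu+2}\langle y\rangle^\mu\}.
\]
On $\bar\cU$ we have $r\ge c\langle y\rangle^\theta$, and hence $\Gamma\le Cr^\gamma$. For large $R$, Lemma \ref{lem-V} applies at $RX$ for all $X\in\bar\cU$. It gives
\begin{equation}\label{eq-Vhat}
[\hat V-v_0]\le CR^{-\delta},\qquad r^2|\cF[\hat V]|\le CR^{-2}\Gamma,\qquad|\hat V-v_0|\le CR^{\mu-\gamma}|X|^\mu .
\end{equation}
Take $e$ small and then $R$ large. By \eqref{eq-taylor}, $\hat V+e\Gamma$ is a supersolution and $\hat V-e\Gamma$ is a subsolution in $\cU$.

\emph{Gluing.} Let $v^+(X)$ be the least of those values $U_s^+(X)$ and $(\hat V+e\Gamma)(X)$ that are defined. At least one is defined. Indeed, a point outside $\cU$ has $r<\rho\langle y\rangle$, so it lies in some $Z_s$ with $s\le2\langle y\rangle$. By \eqref{eq-Us}, only finitely many $s$ matter locally.

On the boundary of its domain, each of these functions is strictly larger than another one that is defined nearby. This follows from \eqref{eq-Us} and \eqref{eq-Vhat} for large $R$:
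\begin{itemize}
\item On $\pd Z_s\cap\{|y|=s\}$ we have $U^+_{2s}-v_0\le es^\mu(2^{\mu-\gamma}+2^\mu a)<U_s^+-v_0$.
\item The set $\pd Z_s\cap\{r=\rho s\}$ lies in $\cU$, and there $\hat V+e\Gamma-v_0<aes^\mu/2\le U^+_s-v_0$.
\item On $\pd\cU$, with $s\le2\langle y\rangle$ as above, $U_s^+-v_0\le2^{\mu+1}e\langle y\rangle^\mu<\hat V+e\Gamma-v_0$.
\end{itemize}
So $v^+$ is locally a minimum of finitely many continuous supersolutions, and it is a supersolution. In the same way the greatest of the values $U_s^-$ and $\hat V-e\Gamma$ is a subsolution $v^-$.

On $Z_s\cap\cU$ we have $|\hat V-v_0|\le aes^\mu/2$. Hence every lower function lies below every upper function, and $v^-\le v^+$. The bound \eqref{eq-rate} for $v^\pm$ follows from \eqref{eq-Us} and \eqref{eq-Vhat}. Far out in any cone, $\hat V-e\Gamma\le v^-\le v^+\le\hat V+e\Gamma$ and $\Gamma\to0$. Thus the functions $R^\gamma v^\pm(X/R)$ have profile $P$.
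\end{proof}

\subsection{Proof of Theorem \ref{thm-unique}}
Uniqueness follows from Proposition \ref{prop-tip}. For constant $P$ the solution is $v_0+P$.

For $d\ge1$ we use Perron's method \cite[\S4]{CIL}. Let $u$ be the supremum of all subsolutions between $v^-$ and $v^+$. Its upper semicontinuous envelope satisfies (S1) by the usual stability argument. It also inherits \eqref{eq-growth}, and hence (S2). So the envelope equals $u$, and $u$ is a subsolution. The lower envelope $u_*$ is a supersolution. Otherwise the bump construction of \cite[Lemma 4.4]{CIL} would give a larger competitor; the bump has nonzero gradient, so it satisfies (S2). Proposition \ref{prop-tip} gives $u\le u_*$. Thus $v_P:=u$ is a solution with profile $P$.

To prove the symmetry, write $v=v_P$ and put
\[
v^\sharp(x,y)=\max_{|x'|\le|x|}v(x',y),\qquad v^\flat(x,y)=\min_{|x'|\ge|x|}v(x',y).
\]
These functions are continuous. Suppose that the maximum defining $v^\sharp(X)$ is attained at $x'$. If $|x'|=|x|$, a rotated copy of $v$ touches $v^\sharp$ from below at $X$. If $|x'|<|x|$, a translated copy does so. Hence $v^\sharp$ is a subsolution. Likewise $v^\flat$ is a supersolution.

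Both functions inherit \eqref{eq-rate}, because $r^\gamma/\gamma\pm Cr^\mu$ is increasing for large $r$. Far out in a cone, \eqref{eq-rate} forces the extremal points to satisfy $|x'|\ge|x|/2$, and $V_P$ is increasing in $r$ there. So both functions have profile $P$. Proposition \ref{prop-tip} gives $v^\sharp\le v^\flat$, and therefore $v^\sharp=v=v^\flat$. \qed

\subsection{Proof of Theorem \ref{thm-necks}}
Let $k=1$. In view of Theorems \ref{thm-asymptotics} and \ref{thm-unique}, we only have to show that the convergence $(v_P)_\lambda\to v_0$ is smooth away from the axis.

We use the small perturbation theorem of Yu Wang \cite[Corollary 1.2]{YW}. Let $\rho_0$ be a smooth solution of a degenerate parabolic equation $\rho_t=F(\rho_{yy},\rho_y,\rho)$, where $F$ is smooth and uniformly elliptic in a neighborhood of the jets of $\rho_0$. The theorem says that a continuous viscosity solution which is sufficiently close to $\rho_0$ in $L^\infty$ is bounded in $C^{2,1/2}$ in the interior, with its jets in that neighborhood.

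Write $v=(v_P)_\lambda$ with $\lambda$ large. For $(y,t)$ in a fixed compact rectangle in $\{t<0\}$, let
\[
\rho(y,t)=\min\{r:\ v(r,y)\ge-t\}.
\]
This function is lower semicontinuous and nonincreasing in $t$. It converges uniformly to $\rho_0=(-\gamma t)^{1/\gamma}$ as $\lambda\to\infty$.

We first recall how level sets are tested. Let $f(X,t)$ be smooth with $Df\ne0$, and put $H_f=\operatorname{div}(Df/|Df|)$. Suppose that $f=v+t=0$ at some point, and that $f\ge0$ on $\{v+t\ge0\}$ nearby. Then at that point
\begin{equation}\label{eq-test}
f_t\le|Df|\,(H_f/m)^\alpha,
\end{equation}
where the power is extended as an odd function. To see this, add to $f$ the fourth power of the distance to the point. On the boundary of a small ball we then have $v+t\le-\eta$ wherever $f\le\eta$, for some $\eta>0$. Choose a smooth function $g$ with $g'>0$, $g(0)=0$, $g>-\eta$, and $g(\eta)$ larger than the maximum of $v+t$ on the ball. Then $v+t-g(f)$ has an interior maximum. There $g'(f)f_t=1$, and (S1) gives \eqref{eq-test}. Now shrink the ball. The reverse inequality for contact from the other side follows in the same way. The same argument at a fixed time gives $H_f\ge0$.

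Apply the last remark to $f=r-\phi(y)$, where $\phi$ touches $\rho(\cdot,t)$ from below. It gives $\phi\phi''\le m(1+\phi'^2)$. If $\Psi'(s)=s^{-m}$, this says that $(\Psi\circ\phi)''\le m\phi^{-m-1}$. So $\Psi(\rho)-Cy^2$ is concave in $y$, and $\rho$ is locally Lipschitz in $y$, uniformly in $t$.

It follows that for small $a>0$ the ball of radius $ca$ about a point with $r=\rho(y,t)-a$ lies in $\{v<-t\}$. By \eqref{eq-growth}, $\rho(y,t+h)\ge\rho(y,t)-a$ for $0\le h<c_0(ca)^\gamma$. Hence $\rho$ is continuous, and its graph is the set $\{v+t=0\}$. By \eqref{eq-test} and its reverse, $\rho$ is a viscosity solution of
\[
\rho_t=-\sqrt{1+\rho_y^2}\,\Bigl(\frac1{\rho\sqrt{1+\rho_y^2}}-\frac{\rho_{yy}}{m(1+\rho_y^2)^{3/2}}\Bigr)^\alpha .
\]
Wang's theorem and the Schauder estimates show that $\rho\to\rho_0$ smoothly. Since $\pd_t\rho_0<0$, we can solve for $t$, and $v\to v_0$ locally smoothly in $\{r>0\}$. \qed

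\subsection{Proof of Corollary \ref{cor-necks}}
Let $d=\deg P\ge1$. By Proposition \ref{prop-intermediate} and its mirror image, $v_P=v_0+O(|X|^d)$ at infinity, and
\begin{equation}\label{eq-on-axis}
v_P=v_0+P+o(|y|^d)\quad\text{for }r\le|y|^{\bar\theta},\qquad\bar\theta>d/\gamma .
\end{equation}
Hence all the sets $K_t$ are compact if and only if $d$ is even and the leading coefficient of $P$ is positive.

By \eqref{eq-PQ}, $\lambda^{\gamma-d}((v_P)_\lambda-v_0)\to h_{P_d}$ in $\{r>0\}$. If the sets $K_t$ are convex, Lemma \ref{lem-convex} shows that $d\le2$ and that $P$ is convex. In particular the profiles $-y^2$ and $y^4$ give nonconvex solutions.

Translating $y$ and adding a constant act on $V_P$, and hence on $v_P$, as they do on $P$. In particular $v_P$ is a translator if $d=1$. By Theorem \ref{thm-necks}, the rescaled solution $(v_P)_\lambda$ again has a profile. By \eqref{eq-on-axis}, that profile has degree $d$, and its leading coefficient is $\lambda^{d-\gamma}$ times that of $P$. Up to symmetries, every profile of degree at most $2$ is therefore one of $0$, $y$, $y^2$ and $-y^2$.

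Together with Theorems \ref{thm-asymptotics} and \ref{thm-unique}, this proves (i) and (ii). For (iii), note that an even degree $d\ge4$ satisfies $d<1+\alpha$ for some $d$ if and only if $\alpha>3$. \qed

\end{document}
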